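\documentclass{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{thm-restate}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=green]{hyperref}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\co}{\colon\thinspace}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ssm}{\smallsetminus}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The Relative Cannon Conjecture]{Convergence groups on the $2$--sphere and the Relative Cannon Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
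We prove the Relative Cannon Conjecture, with no hypothesis on cubulations, torsion or peripheral subgroups. More generally, we prove the Martin--Skora Conjecture for finitely generated non-elementary geometrically finite convergence groups on the $2$--sphere, and we give an infinitely generated counterexample to the unrestricted conjecture.
\end{abstract}

\maketitle

\section{Introduction}

The Cannon Conjecture \cite[Conjecture 5.1]{CS} predicts that a hyperbolic group with $2$--sphere boundary acts geometrically on $\HH^3$. Markovic \cite{Mar} and Ha\"issinsky \cite[Theorem 1.10]{Hai} proved it for cubulated groups. A recent preprint of OpenAI \cite{OAI} proves it in general, by bounding a combinatorial modulus on the boundary.

The Relative Cannon Conjecture predicts that a relatively hyperbolic group whose Bowditch boundary is a $2$--sphere acts properly and geometrically finitely on $\HH^3$ (see \cite[Problem 57]{Kap} and, in this generality, \cite[Conjecture 8.2]{HW}). Einstein and Groves \cite[Theorem 1.1]{EG} proved it when the peripheral subgroups are free abelian and the group acts relatively geometrically on a CAT$(0)$ cube complex. Groves and Manning \cite[\S6]{GMspec} weakened the condition on the action. Pal and Sardar \cite{PS} proved it when the boundary attains its conformal dimension.

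Two further cases follow from \cite{OAI}: free abelian peripheral subgroups, by Groves--Manning--Sisto \cite[Corollary 1.4]{GMS}, and torsion-free groups, by Hruska--Walsh \cite[Theorem 1.4]{HW}. Both reductions use Dehn filling, which torsion can obstruct. A plane crystallographic group containing a rotation of order at least $3$ has no two-ended quotient, so such a cusp has no filling of the kind used in \cite{GMS}. Nor was it known that one can remove such cusps by passing to a finite-index subgroup.

In this paper we work directly on the sphere, and prove the whole conjecture. By a {\em Kleinian group} we mean a discrete subgroup of $\mathrm{Isom}(\HH^3)$.

\begin{restatable}{theorem}{relcannon}\label{t:RC}
Let $(G,\mc P)$ be a finitely generated relatively hyperbolic group whose Bowditch boundary is a $2$--sphere. Then $G$ acts properly and isometrically on $\HH^3$, with image a geometrically finite Kleinian group. If the elements of $\mc P$ are virtually abelian, then the action can be chosen so that the image is a lattice and $\partial(G,\mc P)$ is equivariantly homeomorphic to $\partial\HH^3$.
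\end{restatable}

A convergence group $G$ on $S^2$ is {\em covered} by a group $\Gamma$ if there are an isomorphism $\Gamma\to G$ and an equivariant monotone surjection $S^2\to S^2$ which is a homeomorphism over the domain of discontinuity of $G$. Martin and Skora \cite[Conjecture 6.2]{MS} conjectured that every convergence group on $S^2$ is covered by a Kleinian group; we follow the formulation in \cite{HW}. Theorem \ref{t:RC} is a consequence of the geometrically finite case \cite[Conjecture 8.3]{HW}.

\begin{restatable}{theorem}{gfms}\label{t:GF}
Let $G$ be a finitely generated, non-elementary, geometrically finite convergence group on $S^2$. Then $G$ is covered by a geometrically finite Kleinian group. It is topologically conjugate to a Kleinian group if and only if its parabolic subgroups are virtually abelian.
\end{restatable}

Hruska and Walsh \cite[Theorem 1.2]{HW} proved this when $G$ virtually has no $2$--torsion and either its limit set contains no Sierpi\'nski carpet or the Relative Cannon Conjecture holds. Some finiteness hypothesis is needed.

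\begin{restatable}{theorem}{counter}\label{t:counter}
There is an infinitely generated, torsion-free, orientation-preserving convergence group on $S^2$ which is not covered by any Kleinian group.
\end{restatable}

We do not settle the Martin--Skora Conjecture for finitely generated groups which are not geometrically finite.

The proof of Theorem \ref{t:GF} verifies a uniformization criterion of Bonk and Kleiner \cite{BK}. Its central step, in Section \ref{s:random}, has the same plan as \cite{OAI}, where record scales, localization to a rectangle, and the comparison of pairs of expansions with the same two target regions all appear. We use random curves in place of the limit function of \cite{OAI}, and we replace its two growth cases by one argument which stays out of the cusps and uses the Rapid Decay property. We do not use the theorem of \cite{OAI}, so Theorem \ref{t:RC} includes another proof of it.

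\section{Visual metrics for geometrically finite actions}\label{s:metric}

Let $S=S^2$. A group $G<\mathrm{Homeo}(S)$ is a {\em convergence group} if every sequence of distinct elements has a subsequence $g_n$ converging to a constant $a$, locally uniformly on the complement of a point $b$. We call $a$ {\em attracting} and $b$ {\em repelling}. The attracting points form the limit set $\Lambda$, and $\Omega=S\ssm\Lambda$. The group is {\em non-elementary} if $\Lambda$ is infinite. A point $b$ is {\em conical} if, for some such sequence, $g_nb$ converges to a point other than $a$. It is {\em bounded parabolic} if its stabilizer acts properly and cocompactly on $\Lambda\ssm\{b\}$. The group is {\em geometrically finite} if every limit point is of one of these two types.

In Sections \ref{s:metric}--\ref{s:random}, $G$ is as in Theorem \ref{t:GF} and has virtually abelian parabolic subgroups. Constants implicit in $\lesssim$, $\asymp$ and $O(1)$ depend only on the action and on choices already fixed.

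Let $\mc P$ be a set of conjugacy representatives of the maximal parabolic subgroups. Then $(G,\mc P)$ is relatively hyperbolic, and $\Lambda$ is equivariantly homeomorphic to the boundary of the cusped space $X$ of \cite[\S3]{GM}; see \cite{Yam,Bow,Hru}. This is a locally finite hyperbolic graph. Let $o$ be the identity vertex. Write $|xy|$ for distance in $X$, put $|g|=|o\,(go)|$, and write $|g|_w$ for word length. The horoball $\mc H_P$ over $P\in\mc P$ has vertices $(h,k)$, with $h\in P$ and depth $k\ge0$, and
\begin{equation}\label{e:horo}
|(h,k)(h',k')|=2\log_2\big(2^k+2^{k'}+|h^{-1}h'|_w\big)-k-k'+O(1).
\end{equation}
We write $p$ for the fixed point of $P$, and $x_k=(1,k)$. Up to $O(1)$, the Busemann function $\beta_p(x)=|ox|-2(x|p)_o$ is $P$--invariant, equals $-k$ at $(h,k)$, and is non-negative on $Go$. The group $G$ has the convergence property on the compact space $S\cup X$ obtained by gluing $S$ to $X\cup\Lambda$ along $\Lambda$.

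The group $P$ acts properly on the plane $S\ssm\{p\}$, so it preserves a complete Euclidean or hyperbolic metric there \cite[Theorem 3.5]{HW}. Using Fermi or horocyclic coordinates in the second case, we identify $S\ssm\{p\}$ with $\C$ so that $P$ acts by Euclidean isometries. If $P$ has rank $2$, put $U_p=\emptyset$. If it has rank $1$, we arrange that it preserves $\mathbb R$ and that $\Lambda\ssm\{p\}\subset\{|\im a|<1\}$, and we put $U_p=\{|\im a|>1\}$. In both cases $P$ is cocompact on $\C\ssm U_p$. The translates of the sets $U_p$ are the {\em cusp regions}. Let $\Omega_0$ be their complement in $\Omega$.

We use the following observation.
\begin{itemize}
\item[$(\dagger)$] Suppose that $g_n$ has attracting point $a$ and that each $g_n$ minimizes $|\cdot|$ in $g_nP$. Then $p$ is not the repelling point, and hence $g_n(U_p\cup\mc H_P)\to a$.
\end{itemize}
Indeed, if $g_n^{-1}o\to p$ then geodesics from $g_n^{-1}o$ to $o$ eventually enter $\mc H_P$ at a vertex $ho\ne o$, and $|g_nh|<|g_n|$.

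\begin{proposition}\label{p:cocompact}
After rescaling the coordinates, the cusp regions have disjoint closures in $\Omega$, and $G$ acts cocompactly on $\Omega_0$.
\end{proposition}
\begin{proof}
Suppose that no rescaling gives disjointness. Then there are $P,P'\in\mc P$, elements $g_n$ with $g_np\neq p'$, and points $a_n$ such that $|\im a_n|\to\infty$ in the coordinate at $p$ and $|\im g_na_n|\to\infty$ in the coordinate at $p'$. We may take $g_n$ shortest in $P'g_nP$. Since $a_n\to p$ and $g_na_n\to p'$, no element occurs infinitely often. By $(\dagger)$ a subsequence has attracting point $p'$, contradicting $(\dagger)$ for $g_n^{-1}$.

Fix a metric $\sigma$ on $S\cup X$ and a small $\epsilon>0$. For $z\in\Omega_0$, the set of $g$ with $\sigma(gz,go)>\epsilon$ is finite and contains $1$. Choose $g_z$ in it with $|g_z|$ maximal. We claim that the points $g_zz$ lie in a compact subset of $\Omega$. If not, there are $z_n$ with $y_n=g_{z_n}z_n\to\xi\in\Lambda$ and $u_n=g_{z_n}o\to u\ne\xi$. We find $h_n\in G$ such that, for large $n$,
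\[ \sigma(h_ny_n,h_nu_n)>\epsilon \quad\text{and}\quad |h_n|>2(u_n|h_n^{-1}o)_o .\]
The second inequality says that $|h_ng_{z_n}|>|g_{z_n}|$, so this contradicts maximality.

If $\xi$ is not parabolic, a geodesic from $u$ to $\xi$ meets $Go$ arbitrarily close to $\xi$. Take $h_n=h$, with $h^{-1}o$ far along it. Then $(h\xi|hu)_o=O(1)$, which bounds $\sigma(h\xi,hu)$ below by a uniform constant. If $\xi=gp$, choose $h_n\in Pg^{-1}$ moving $y_n$ into a fixed compact subset of $\C\ssm U_p$. This sequence has repelling point $\xi$ and attracting point $p$, so $h_nu_n\to p$. In both cases the first inequality holds if $\epsilon$ was chosen small enough, and the second holds because $u\neq\xi$.
\end{proof}

Give $\Omega$ a $G$--invariant Riemannian metric which equals $|da|/|\im a|$ on each $U_p$, by extending over the compact $2$--orbifold $G\backslash\Omega_0$. It has bounded geometry. Write $\dist$ for its distance function, with $\dist(a,b)=\infty$ for distinct $a,b\in S$ which do not lie in a common component of $\Omega$.

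For $a\in\C=S\ssm\{p\}$, let $y(a)=|\im a|$ if $a\in U_p$ and $y(a)=1$ otherwise. Choose $h_a\in P$ with $h_a0$ nearest to $a$, and put $\hat a=(h_a,\lfloor\log_2y(a)\rfloor)\in\mc H_P$. Define $\pi\co S\to X\cup\Lambda$ as follows. It is the identity on $\Lambda$. Fix a compact $K_0\subset\Omega_0$ with $GK_0=\Omega_0$, and send $z\in\Omega_0$ to some $go$ with $z\in gK_0$. On $U_p$ put $\pi a=\hat a$, and extend to the other cusp regions using coset representatives.

The map $\pi$ is equivariant up to bounded error, and $|\pi a\,\pi b|=O(1)$ for $a,b\in\Omega$ with $\dist(a,b)\le1$. By the convergence property and $(\dagger)$, a sequence $z_n$ converges to $\xi\in\Lambda$ if and only if $\pi z_n$ does.

For a vertex $x\in X$ put
\[ q_x(a,b)=2^{-(\pi a|\pi b)_x}\min\{1,\dist(a,b)\}. \]
Then $q_x(a,c)\lesssim\max\{q_x(a,b),q_x(b,c)\}$. This is hyperbolicity if $\dist(a,b)$ and $\dist(b,c)$ are both at least $1$. If just one is less than $1$, the corresponding projections are boundedly close. If both are, we also use the triangle inequality for $\dist$. So, for a small fixed $\theta>0$, the usual chain construction applies.

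\begin{definition}
Let $d_x$ be a metric on $S$ with $q_x^\theta\lesssim d_x\le q_x^\theta$, uniformly in $x$. Put $d=d_o$. Balls and diameters refer to $d$ unless we say otherwise.
\end{definition}

These metrics induce the topology of $S$. We have $\diam S\le1$ and $d_{gx}(ga,gb)\asymp d_x(a,b)$.

Suppose that $z\in S$, that $x$ is boundedly close to a geodesic $[o,\pi z]$, and that $r\asymp2^{-\theta|ox|}$. Then $(x|\pi a)_o=\min\{|ox|,(\pi z|\pi a)_o\}+O(1)$, so
\begin{equation}\label{e:shadow}
2^{-\theta(x|\pi a)_o}\asymp r+d(z,a).
\end{equation}
(If $\dist(z,a)<1$, both sides are comparable to $r$.) The identity $(u|v)_x=(u|v)_o+|ox|-(x|u)_o-(x|v)_o$ now gives
\begin{equation}\label{e:zoom}
d_x(a,b)\asymp\frac{r\,d(a,b)}{(r+d(z,a))(r+d(z,b))}.
\end{equation}

If $z\in\Omega$ and $s=2^{-\theta|o\,\pi z|}$, then $d(z,\cdot)\gtrsim s\min\{1,\dist(z,\cdot)\}^\theta$, and $d\asymp s\dist^\theta$ on the Riemannian unit ball about $z$. So there is $c_0>0$ such that, whenever $r\le c_0s$, the ball $B(z,3r)$ lies in a disc on which $d/r$ is uniformly bi-Lipschitz to the $\theta$--th power of a Euclidean metric. We call such a ball $B(z,r)$ {\em flat}. For every other ball of radius $r\le1$, there is a vertex $x\in[o,\pi z]$ for which \eqref{e:zoom} holds.

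Every vertex is a translate of $o$ or of some $x_k$, so it remains to describe the metrics $d_{x_k}$. For $a,b\in\C$ put $d_p(a,b)=d(a,b)/\big(d(a,p)\,d(b,p)\big)$.

\begin{proposition}\label{p:cusp}
The following hold for $a,b\in\C$.
\begin{enumerate}
\item $d_p(ha,hb)\asymp d_p(a,b)$ for all $h\in P$.
\item $1+d_p(a,b)\asymp1+|a-b|^\theta$. If $y(a)\ge2$ then $d_p(a,b)\asymp|a-b|^\theta$.
\item $d_{x_k}(a,b)\asymp2^{-\theta k}d_p(a,b)\,(1+2^{-k}|a|)^{-\theta}(1+2^{-k}|b|)^{-\theta}$.
\end{enumerate}
Consequently, if $\chi$ is the chordal metric on $S=\C\cup\{\infty\}$, then
\begin{equation}\label{e:round}
d_{x_k}(a,b)+2^{-\theta k}\asymp\chi(2^{-k}a,2^{-k}b)^\theta+2^{-\theta k}.
\end{equation}
\end{proposition}
\begin{proof}
Put $\langle u,v\rangle=(u|p)_o+(v|p)_o-(u|v)_o$. Up to $O(1)$, this is the value of $-\beta_p$ at the center of the triangle $u,v,p$. Since
\[ d_p(a,b)^{1/\theta}\asymp2^{\langle\pi a,\pi b\rangle}\min\{1,\dist(a,b)\}, \]
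we obtain (1).

The ray from $\pi a$ to $p$ passes boundedly close to $\hat a$. This is clear for $a\in U_p$. Otherwise $h_a^{-1}a$ lies in a fixed compact subset of $\C$, whose image under $\pi$ stays away from $p$. Approximation by trees gives
\[ \langle\hat a,v\rangle=\max\{\langle\pi a,v\rangle,\log_2y(a)\}+O(1), \]
and the second term in the maximum can be omitted if $a\in U_p$. Taking $v=o$ and using \eqref{e:horo}, we get $d(a,p)\asymp(1+|a|)^{-\theta}$. With \eqref{e:zoom} for $z=p$, this proves (3). Applying the same formula to both $a$ and $b$, we get
\begin{equation}\label{e:height}
1+2^{\langle\pi a,\pi b\rangle}\asymp y(a)+y(b)+|a-b|,
\end{equation}
where the summand $1$ can be omitted if $a\in U_p$.

If $y(a)\ge2$ then $\min\{1,\dist(a,b)\}\asymp\min\{1,|a-b|/y(a)\}$, and (2) follows. Suppose that $y(a),y(b)\le2$. If $\dist(a,b)\ge1$ then (2) is \eqref{e:height}. If $\dist(a,b)<1$ then $\langle\pi a,\pi b\rangle\le O(1)$, so $d_p(a,b)$ and $|a-b|$ are both bounded. Finally, \eqref{e:round} follows from (2) and (3).
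\end{proof}

A metric space is {\em LLC} if there is $\lambda$ such that any two points of a ball $B(z,r)$ can be joined inside $B(z,\lambda r)$, and any two points outside $B(z,r)$ can be joined outside $B(z,r/\lambda)$. We obtain this with paths. For Bowditch boundaries, doubling and the first condition were studied by Mackay and Sisto \cite{MaS}.

\begin{proposition}\label{p:LLC}
The space $(S,d)$ is doubling and LLC.
\end{proposition}
\begin{proof}
For every $\epsilon>0$ there is $\epsilon'>0$ such that each metric $d_x$ has the following two properties. First, $S$ is covered by at most $1/\epsilon'$ sets of diameter at most $\epsilon$. Second, two points at distance at least $\epsilon$ from a point $c$ are joined by a path at distance at least $\epsilon'$ from $c$. For $x=x_k$ with $k$ large in terms of $\epsilon$, these follow from \eqref{e:round} and the same properties of the round sphere. Up to translation only finitely many vertices remain, and for those we use uniform continuity of a homeomorphism to the round sphere.

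The proposition is clear for flat balls and for balls of radius bounded below. For any other ball $B(z,r)$, take $x$ as in \eqref{e:zoom}. On $B(z,2r)$ we have $d_x\asymp d/r$, so the first property gives doubling. The second, with $c=z$, joins points outside $B(z,r)$ by a path on which $d(z,\cdot)\gtrsim r$. Now take $c$ with $d(z,c)\ge\frac12\diam S$. Then $d_x(\cdot,c)\gtrsim1$ on $B(z,r)$, while $d_x(a,c)\lesssim r/d(z,a)$ for all $a$. So the second property joins points of $B(z,r)$ by a path on which $d(z,\cdot)\lesssim r$.
\end{proof}

\section{Combinatorial modulus and cusps}\label{s:mod}

For $0<\delta\le1$ choose a maximal $\delta$--separated set $V_\delta\subset S$. The balls $B(v,\delta)$, for $v\in V_\delta$, are the {\em cells}.

\begin{definition}
A weight $\rho\co V_\delta\to[0,\infty)$ is {\em admissible} for a family $\mc F$ of paths if each path in $\mc F$ meets cells of total weight at least $1$. Its {\em mass} is $\sum_v\rho(v)^2$. The least mass of an admissible weight is $\Mod_\delta\mc F$.
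\end{definition}

Let $\mc F(z,r)$ be the family of paths in $\overline B(z,2r)$ of diameter at least $r$. Every path from $B(z,r)$ to the complement of $B(z,2r)$ has a subpath in $\mc F(z,r)$.

\begin{theorem}\cite[Theorem 11.1]{BK}\label{t:BK}
Let $(S,d)$ be a doubling LLC metric $2$--sphere. Suppose there is $C$ such that $\limsup_{\delta\to0}\Mod_\delta\mc F(z,r)\le C$ for all $z\in S$ and $r\le 1$. Then $(S,d)$ is quasisymmetric to the round sphere.
\end{theorem}

Bonk and Kleiner state this for chains in a sequence of $K$--approximations, joining a ball $B$ to the complement of a fixed multiple of $B$. The nerves of the covers $\{B(v,2\delta)\}$ are such approximations. By LLC, each chain is within $C'\delta$ of a path. So replacing $\rho(v)$ by the sum of $\rho$ over $B(v,(C'+1)\delta)$ makes a weight admissible for chains, and increases its mass by a bounded factor.

We use two standard estimates (compare \cite[\S2]{BoK}).
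\begin{itemize}
\item[(T)] If $f\co U\to S$ satisfies $d(fa,fb)\asymp t\,d(a,b)$, and $\mc F$ consists of paths in $U$, then $\Mod_\delta\mc F\lesssim\Mod_{t\delta}f\mc F$ for $\delta\le1/t\le1$.
\item[(E)] If $(U,d/s)$ is uniformly bi-Lipschitz to a subset of $(\{|a|\le1\},|\cdot|^\theta)$, then the paths in $U$ of diameter $\gtrsim s$ have $\Mod_\delta\lesssim1$ for $\delta\le s$.
\end{itemize}
For (T), give a $\delta$--cell the total weight of the $t\delta$--cells which meet its image, and use doubling. For (E), note that $U$ meets $\lesssim(s/\delta)^{2/\theta}$ cells, that each path meets $\gtrsim(s/\delta)^{1/\theta}$ of them, and use a constant weight.

For a constant $d_0>0$, let $M(\delta)$ be the modulus $\Mod_\delta$ of the family of all paths of diameter at least $d_0$. Put $M^*(\delta)=\sup\{M(\delta'):\delta\le\delta'\le1\}$.

\begin{proposition}\label{p:local}
There are $d_0$ and $C$ such that, for every $z\in S$ and $r\le1$, we have $\Mod_\delta\mc F(z,r)\le C(1+M^*(\delta))$ for all sufficiently small $\delta$.
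\end{proposition}
\begin{proof}
For flat balls use (E). Otherwise there are $f\in G$ and a vertex $x$, equal to $o$ or to some $x_k$, such that $d_x(fa,fb)\asymp d(a,b)/r$ on $U=\overline B(z,2r)$. If $x$ has depth at most a fixed constant $k_0$ then $d_x\asymp d$, and (T) applies provided $d_0$ is small.

Suppose that $x=x_k$ with $k>k_0$, and let $\gamma\in\mc F(z,r)$. If $k_0$ is large then \eqref{e:round} shows that $2^{-k}f\gamma$ has chordal diameter $\gtrsim1$. So $f\gamma$ has a subpath of Euclidean diameter $\gtrsim2^k$ in a disc $\{|a|\le C'2^k\}$. Cover this disc by $\lesssim4^k$ squares of the integer grid, and let $\square_j$ be the concentric closed squares of side $3$. Put $U_j=U\cap f^{-1}\square_j$. Let $\mc F_j$ consist of the paths in $U_j$ whose images under $f$ have Euclidean diameter at least $1$. Then $\gamma$ has a subpath in $\mc F_j$ for $\gtrsim2^k$ values of $j$.

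Put $s=2^{-\theta k}r$. By Proposition \ref{p:cusp}(3), $d(a,b)\asymp s\,d_p(fa,fb)$ on $U_j$. If $y\ge2$ on $\square_j$, then Proposition \ref{p:cusp}(2) and (E) give $\Mod_\delta\mc F_j\lesssim1$. Otherwise some $h_j\in P$ moves $\square_j$ into a fixed compact subset of $\C$. On this set $d_p\asymp d$, and paths of Euclidean diameter at least $1$ have diameter at least $d_0$, if $d_0$ is small. Applying (T) to $h_jf$ gives $\Mod_\delta\mc F_j\lesssim M^*(\delta)$.

Take optimal weights $\rho_j$ for the $\mc F_j$. They are supported on cells meeting $U_j$, and for small $\delta$ each cell meets at most $16$ of the compact sets $U_j$. A bounded multiple of $2^{-k}\sum_j\rho_j$ is admissible for $\mc F(z,r)$, and its mass is $\lesssim4^{-k}\cdot4^k(1+M^*(\delta))$.
\end{proof}

\section{Random crosscuts and Rapid Decay}\label{s:random}

Fix $d_0$ as in Proposition \ref{p:local}. In this section we prove the following.

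\begin{theorem}\label{t:bounded}
The function $M$ is bounded.
\end{theorem}

Suppose not. We will construct a random curve which almost never meets independent translates of itself, and which meets small balls with square-summable probabilities. We then show that these properties are incompatible.

Since $M$ is bounded on each interval $[\delta,1]$, there are $\delta_i\to0$ with $M(\delta_i)\ge\frac12M^*(\delta_i)\to\infty$. Choose finitely many charts in which $[-3,3]^2$ has diameter less than $d_0$, and whose squares $(-1,1)^2$ cover $S$. In a chart put $Q=[-3,3]\times[1,2]$. A {\em crosscut} of $Q$ is an arc in $[-2,2]\times[1,2]$ which joins the bottom of $Q$ to the top and otherwise lies in $\operatorname{int}Q$.

A path of diameter at least $d_0$ starts in some $(-1,1)^2$ and leaves $[-2,2]^2$. So it contains a crosscut of one of the four rotated copies of $Q$ in that chart. Modulus is subadditive. After passing to a subsequence, we may therefore fix one rectangle $Q$ whose crosscuts have $\Mod_{\delta_i}$ equal to $m_i$, where
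\[ m_i\gtrsim1+M^*(\delta_i)\to\infty .\]
Let $D=S\ssm\operatorname{int}Q$. This is a closed disc containing the endpoints of all crosscuts.

Each crosscut $\gamma$ has an incidence vector $1_\gamma\in\{0,1\}^{V_{\delta_i}}$, recording the cells it meets. Let $w_i$ be the vector of least norm in the convex hull of these vectors. Then $\langle w_i,1_\gamma\rangle\ge\|w_i\|^2$ for all $\gamma$, so $w_i/\|w_i\|^2$ is admissible. Hence
\begin{equation}\label{e:energy}
\sum_vw_i(v)^2\le1/m_i .
\end{equation}
There is a finitely supported probability measure $\mu_i$ on crosscuts for which $w_i(v)$ is the probability of meeting the cell $B(v,\delta_i)$. (This is the probabilistic form of modulus, as in \cite{AP}.)

From now on all limits in $i$ are taken along a fixed non-principal ultrafilter. Say that $\gamma$ {\em separates} $E$ from $F$ if they lie in different components of $Q\ssm\gamma$. Put
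\[ w(E)=\lim_i\mu_i\{\gamma:\gamma\cap E\ne\emptyset\},\qquad \sep(E,F)=\lim_i\mu_i\{\gamma:\gamma\text{ separates $E$ from }F\}. \]

\begin{proposition}\label{p:basic}
The following hold.
\begin{enumerate}
\item $\sum_{z\in V_r}w(B(z,r))^2\lesssim1$, uniformly in $r$.
\item $w(E)=0$ for every compact $E\subset\Omega$.
\item For each $h\in G$, $\lim_i(\mu_i\times\mu_i)\{(\gamma,\gamma'):h\gamma\cap\gamma'\neq\emptyset\}=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (1) we may assume that $r$ is so small that each crosscut meeting $B(z,r)$ leaves $B(z,2r)$. Let $\rho$ be an optimal weight for $\mc F(z,r)$ at scale $\delta_i<r$. The probability of meeting $B(z,r)$ is at most $\sum_v\rho(v)w_i(v)$. By Cauchy--Schwarz, its square is at most
\[ \Mod_{\delta_i}\mc F(z,r)\sum_{v\in B(z,3r)}w_i(v)^2 .\]
For large $i$ the first factor is $\lesssim m_i$, by Proposition \ref{p:local}. Summing over $z$ and using \eqref{e:energy} and doubling gives (1). For flat balls the first factor is bounded, which gives (2).

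The probability in (3) is at most the sum of $w_i(v)w_i(v')$ over the pairs with $hB(v,\delta_i)\cap B(v',\delta_i)\ne\emptyset$. Since $h$ is bi-Lipschitz, each cell occurs in a number of pairs bounded in terms of $h$. Now apply \eqref{e:energy}.
\end{proof}

For $g\in G$ put $r_g=2^{-\theta|g|}$, and choose $c_g\in\Lambda$ with $go$ boundedly close to the ray $[o,c_g)$. (One end of the $g$--translate of a fixed bi-infinite geodesic will do.) By \eqref{e:zoom},
\begin{equation}\label{e:expand}
d(g^{-1}a,g^{-1}b)\asymp\frac{r_g\,d(a,b)}{(r_g+d(c_g,a))(r_g+d(c_g,b))}.
\end{equation}
By \eqref{e:shadow} and the identity $(go|gu)_o+(g^{-1}o|u)_o=|g|$,
\begin{equation}\label{e:poles}
\big(r_g+d(c_g,ga)\big)\big(r_g+d(c_{g^{-1}},a)\big)\asymp r_g .
\end{equation}
If $|g|=|g'|$ and $d(c_g,c_{g'})\lesssim r_g$, then $|g^{-1}g'|=O(1)$, so there are boundedly many such $g'$ for each $g$. Thus Proposition \ref{p:basic}(1) gives, for each $A$, a constant $C(A)$ with
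\begin{equation}\label{e:l2}
\sum_{|g|=n}w\big(\overline B(c_g,Ar_g)\big)^2\le C(A)\quad\text{for all }n.
\end{equation}

The next result lets us follow a curve to smaller scales without going deep into a cusp. We write $\lambda B_g=\overline B(c_g,\lambda Ar_g)$, with $A$ as in its statement.

\begin{proposition}\label{p:thick}
There are $R$, $A\ge2$ and $C_1$ with the following property. Let $g\in G$, let $n\ge|g|$ be an integer, and put $t=2^{-\theta n}$. Suppose that $E\subset2B_g$ is connected, lies within $t$ of $\Lambda$, and has diameter at least $C_1\sqrt{r_gt}$. Then $E$ meets $\frac12B_{g'}$ for some $g'$ with $\big||g'|-n\big|\le R$.
\end{proposition}
\begin{proof}
For $a\in E$ choose $z_a\in\Lambda$ within $t$ of $a$. Let $v_a$ be the vertex at distance $n$ from $o$ on a ray to $z_a$. There is $R$ such that $|v_av_b|\le R$ whenever $d(a,b)\le t$. If some $v_a$ is within $R$ of some $g'o$, then $d(a,c_{g'})\lesssim r_{g'}$, with a constant independent of $A$. We choose $A$ so that this implies $a\in\frac12B_{g'}$.

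Otherwise all the $v_a$ have depth more than $R$, so by connectedness they lie in a single horoball. Let $p'$ be its center and $\beta$ the corresponding translate of some $\beta_p$. Put $u_a=(z_a|p')_o$. If $u_a$ is finite, then at time $u$ on the ray to $z_a$ we have $\beta=|u-u_a|+\mathrm{const}+O(1)$. At time $|g|$ the ray is boundedly close to $go$, so $\beta\ge-O(1)$. At time $n$ we have $\beta\le O(1)$. Therefore either $n-|g|=O(1)$, or $u_a\ge\frac12(n+|g|)-O(1)$ for all $a$. In the first case $\diam E\lesssim r_g\lesssim\sqrt{r_gt}$. In the second, $d(a,p')\lesssim\sqrt{r_gt}$ for all $a\in E$. Both are impossible if $C_1$ is large.
\end{proof}

For an integer $\ell>2R$ put $T_n=\{g:\big||g|-n\ell\big|\le R\}$ and $t_n=2^{-\theta n\ell}$. Call $g'\in T_{n+1}$ a {\em child} of $g\in T_n$ if $B_{g'}$ meets $2B_g$. Each element has at most $C_0$ parents, where $C_0$ is independent of $\ell$.

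A path from $B_g$ to the complement of $2B_g$ has $\gtrsim2^{\theta\ell/2}$ subpaths in $2B_g$ of diameter at least $C_1\sqrt{r_gt_{n+1}}$, at mutual distances at least $\sqrt{r_gt_{n+1}}$. For large $\ell$ these distances exceed the diameter of $B_{g'}$ for all $g'\in T_{n+1}$. By Proposition \ref{p:thick} we may therefore fix $\ell$ so that the following holds.
\begin{itemize}
\item[$(\star)$] Let $g\in T_n$, and let $\gamma$ be a path from $B_g$ to the complement of $2B_g$ such that $\gamma\cap2B_g$ lies within $t_{n+1}$ of $\Lambda$. Then $\gamma\cap2B_g$ meets $\frac12B_{g'}$ for at least $10^5C_0$ children $g'$ of $g$.
\end{itemize}

Every crosscut has a subarc of definite diameter in the compact set $K=[-2,2]\times[\frac43,\frac53]\subset\operatorname{int}Q$. Take $n_0$ large. By Proposition \ref{p:basic}(2), crosscuts lie within $t_{n_0}$ of $\Lambda$ with limiting probability $1$. Proposition \ref{p:thick}, with $g=1$, then gives $g_0\in T_{n_0}$ such that $B_{g_0}$ meets $K$ and $w(B_{g_0})>0$.

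For $n\ge n_0$ let $\mc D_n\subset T_n$ be the set of descendants of $g_0$. If $n_0$ is large, the balls $3B_g$ of all descendants lie in one compact set $K'\subset\operatorname{int}Q$. In particular every crosscut leaves them. If $g'$ is a child of $g$ then $|g^{-1}g'|=O(1)$, so $g^{-1}g'$ lies in a fixed finite set. Hence
\begin{equation}\label{e:word}
|g|_w\lesssim n\ \text{ for }g\in\mc D_n,\qquad\log\#\mc D_n\lesssim n .
\end{equation}

By \eqref{e:expand}, there is a finite cover $\mc E$ of $S$ by connected sets such that $\diam gE<2^{-\theta R}t_{n+1}$ whenever $g\in T_n$, $E\in\mc E$ and $gE$ meets $2B_g$. Put $\kappa=1/(100\,\#\mc E)$.

\begin{definition}
Let $0<\tau\le1$. An element $g$ is {\em $\tau$--split} by $E,F\in\mc E$ if $w(gE)$, $w(gF)$ and $\sep(gE,gF)$ are all at least $\kappa\tau$.
\end{definition}

\begin{proposition}\label{p:dichotomy}
Suppose that $g\in\mc D_n$, that $w(B_g)\ge\tau$, and that $g$ is not $\tau$--split by any pair. Then $g$ has at least $10^5C_0$ children $g'$ with $w(B_{g'})\ge\tau/100$.
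\end{proposition}
\begin{proof}
Consider the sets $gE$, for $E\in\mc E$, which meet $2B_g$. They lie in $\operatorname{int}Q$. Call such a set {\em light} if $w(gE)<\kappa\tau$, {\em heavy} if $w(gE)\ge\tau/100$, and {\em medium} otherwise.

Suppose that some crosscut $\gamma$ meets $B_g$ and meets no light or medium set. The closure of a heavy set meets $\Lambda$, by Proposition \ref{p:basic}(2), so $(\star)$ applies to $\gamma$. For each child $g'$ that it provides, some heavy set meets $\frac12B_{g'}$ and hence lies in $B_{g'}$. This is the desired conclusion.

Suppose there is no such crosscut. Then the set $\mc G$ of crosscuts which meet a medium set satisfies $\lim\mu_i(\mc G)\ge0.99\tau$. For each $\gamma\in\mc G$ choose a medium set $E(\gamma)$ which it meets. Choose $\gamma_1,\gamma_2,\gamma_3$ independently according to $\mu_i$ conditioned on $\mc G$. By Proposition \ref{p:basic}(3) with $h=1$, they are disjoint with limiting probability $1$. Exactly one of three disjoint crosscuts separates the other two, and by symmetry it is $\gamma_2$ with limiting probability $1/3$. The limiting probability that $\gamma_2$ meets $E(\gamma_1)$ or $E(\gamma_3)$ is at most $2/99$. These sets are connected, so $\gamma_2$ separates them with limiting probability more than $1/4$. There are only finitely many pairs of medium sets, so one pair has $\sep\ge0.99\tau/4\ge\kappa\tau$. Thus $g$ is $\tau$--split, a contradiction.
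\end{proof}

\begin{proposition}\label{p:pair}
Suppose that $g_1$ and $g_2$ are $\tau$--split by the same pair $E,F$. Let $h=g_2g_1^{-1}$, and suppose that $hD\cap D=\emptyset$. Then $w(hD)+w(h^{-1}D)\ge\kappa\tau$.
\end{proposition}
\begin{proof}
Suppose not. Choose crosscuts $\alpha,\beta,\gamma$ independently according to $\mu_i$. Each of the following events has positive limiting probability:
\begin{itemize}
\item $\alpha$ meets $g_1E$ and misses $h^{-1}D$;
\item $\beta$ meets $g_1F$ and misses $h^{-1}D$;
\item $\gamma$ separates $g_2E$ from $g_2F$ and misses $hD$.
\end{itemize}
By Proposition \ref{p:basic}(3), there are crosscuts which satisfy all three conditions and such that $\gamma$ misses $h\alpha$ and $h\beta$. The connected set $h(\alpha\cup D\cup\beta)$ then misses $D\cup\gamma$, so it lies in one component of $Q\ssm\gamma$. But it meets both $g_2E$ and $g_2F$.
\end{proof}

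Finitely generated virtually abelian groups have the Rapid Decay property \cite{Jol}. A group which is hyperbolic relative to groups with this property also has it, by Dru\c tu and Sapir \cite[Theorem 1.1]{DS}. So there is a polynomial $\Phi_0$ such that
\begin{equation}\label{e:RD}
\|f_1*f_2\|_2\le\Phi_0(n)\|f_1\|_2\|f_2\|_2
\end{equation}
for all $f_1,f_2\in\ell^2(G)$ with $f_1$ supported on elements of word length at most $n$.

\begin{proposition}\label{p:count}
There is a polynomial $\Phi$ such that, for all $n\geq n_0$ and $0<\tau\le1$, at most $\Phi(n)/\tau$ elements of $\mc D_n$ are $\tau$--split.
\end{proposition}
\begin{proof}
Fix $E,F\in\mc E$. It suffices to bound the set $\Sigma$ of elements of $\mc D_n$ which are $\tau$--split by this pair. Let $g_1,g_2\in\Sigma$ and $h=g_2g_1^{-1}$. Then
\[ (ho|g_2o)_o=\tfrac12\big(|h|+|g_2|-|g_1|\big)\ge\tfrac12|h|-R, \]
so $d(c_h,c_{g_2})\lesssim\sqrt{r_h}$. Similarly $d(c_{h^{-1}},c_{g_1})\lesssim\sqrt{r_h}$. The points $c_{g_1}$ and $c_{g_2}$ lie in $K'$, which is at positive distance from $D$. By \eqref{e:poles} there are therefore constants $R'$ and $A'$, independent of $n$ and $\tau$, such that if $|h|\ge R'$ then
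\[ hD\subset\overline B(c_h,A'r_h)\subset S\ssm D .\]

Put $\phi(h)=w(hD)$ if $h\in\Sigma\Sigma^{-1}$ and $|h|\ge R'$, and $\phi(h)=0$ otherwise. Since $|h|\le2n\ell+2R$ on $\Sigma\Sigma^{-1}$, \eqref{e:l2} gives $\|\phi\|_2^2\lesssim n$. Let $f=1_\Sigma*1_{\Sigma^{-1}}$, so that $f(h)=f(h^{-1})$ is the number of pairs with $g_2g_1^{-1}=h$. At most $C\,\#\Sigma$ pairs have $|h|<R'$, for a constant $C$. Sum Proposition \ref{p:pair} over the other pairs, and use \eqref{e:word} and \eqref{e:RD}. For a constant $C'$ we get
\[ \kappa\tau\big((\#\Sigma)^2-C\,\#\Sigma\big)\le2\langle f,\phi\rangle\le2\|f\|_2\|\phi\|_2\lesssim\sqrt n\,\Phi_0(C'n)\,\#\Sigma .\]
Hence $\tau\,\#\Sigma$ is bounded by a polynomial in $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:bounded}]
Put
\[ L_n=\sum_{g\in\mc D_n}w(B_g),\qquad N_n(\tau)=\#\{g\in\mc D_n:w(B_g)\ge\tau\}. \]
By $(\star)$ and Proposition \ref{p:basic}(2), the sum of $w(B_{g'})$ over the children of $g\in\mc D_n$ is at least $10^5C_0\,w(B_g)$. Each child has at most $C_0$ parents, so $L_{n+1}\ge10^5L_n$. Also $L_{n_0}>0$. On the other hand,
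\[ L_n=\int_0^1N_n(\tau)\,d\tau\le1+\log(\#\mc D_n)\,\sup_\tau\tau N_n(\tau). \]
By \eqref{e:word}, $\sup_\tau\tau N_n(\tau)$ grows exponentially. So we can choose $n$ and $\tau$ with $\tau N_n(\tau)\ge2\Phi(n)$, and with $n$ so large that $0<\Phi(n'+1)\le2\Phi(n')$ for all $n'\ge n$.

By Proposition \ref{p:count}, at least half of the elements counted by $N_n(\tau)$ are not $\tau$--split. Put $\tau'=\tau/100$. Proposition \ref{p:dichotomy} gives $N_{n+1}(\tau')\ge\frac12\cdot10^5N_n(\tau)$. Therefore
\[ \tau'N_{n+1}(\tau')\ge500\,\tau N_n(\tau)\ge2\Phi(n+1),\qquad(\tau')^2N_{n+1}(\tau')\ge5\,\tau^2N_n(\tau). \]
The first inequality allows us to repeat this step indefinitely. The second then shows that
\[ \sum_{g\in\mc D_{n+k}}w(B_g)^2\ge5^k\tau^2N_n(\tau)\to\infty .\]
On $\mc D_{n+k}$ the length $|g|$ takes at most $2R+1$ values, so this contradicts \eqref{e:l2}.
\end{proof}

\section{A convergence group with no Kleinian cover}\label{s:counter}

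This section is independent of the previous three. We blow up an orbit of a Kleinian group, in the manner of Denjoy, and then use a length--area argument like that of Rodin and Sullivan \cite{RS}.

\counter*
\begin{proof}
{\em The group.} Take the packing of $\C$ by circles of radius $1/2$ centered at the points of $\Z[e^{i\pi/3}]$. For each triangular interstice $v$, let $C_v$ be the circle through its three corners. Call two interstices {\em adjacent} if they share a corner; this defines the honeycomb graph. The circles $C_v$ and $C_u$ are tangent if $v$ and $u$ are adjacent, and disjoint otherwise. The hemispheres over both families of circles bound a right-angled polyhedron in upper half-space, which contains the horoball above height $1/2$.

Let $W$ be its reflection group. Map $W$ onto $(\Z/2)^2$ by sending the reflections in the two families to the two standard generators, and let $H$ be the kernel. Then $H$ is Kleinian, torsion-free and orientation-preserving. It is infinitely generated, since it has finite index in $W$. The horoball is disjoint from all its other translates. So $\infty$ is not conical, and each $h\in H\ssm\{1\}$ has the form
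\[ h(z)=a+\frac{\lambda}{z-b}\quad\text{with }|\lambda|\le1 .\]

{\em The action.} Let $O=H\infty$. Replace each $c\in O$ by a disc $\Delta_c$, the cone on the circle of tangent directions at $c$. More precisely, do this for finite subsets of $O$, and let $\widehat S$ be the inverse limit of the resulting spheres. An inverse limit of a sequence of $2$--spheres under monotone surjections is a $2$--sphere (Brown's theorem; see \cite[Theorem 3.2]{HW}), so $\widehat S\cong S^2$. The group $H$ acts on $\widehat S$ by orientation-preserving homeomorphisms, and the projection $\varpi\co\widehat S\to\widehat\C$ is equivariant. If $z_n\to\infty$ in $\C$ and $z_n/|z_n|$ converges, then the fibers $\varpi^{-1}(z_n)$ converge to the corresponding point of $\partial\Delta_\infty$.

To check the convergence property, take a sequence of distinct non-trivial elements $h_n(z)=a_n+\lambda_n/(z-b_n)$, with attracting point $a_0$ and repelling point $b_0$ in $\widehat\C$. After multiplying on both sides by fixed elements, we may assume that $a_0,b_0\notin O\ssm\{\infty\}$. Since $\infty$ is not conical, $a_n=h_n\infty\to a_0$ and $b_n=h_n^{-1}\infty\to b_0$. Pass to a subsequence so that $\Delta_{a_n}$ and $\Delta_{b_n}$ converge to points $a$ and $b$ of $\widehat S$.

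Let $y_n\to y\neq b$, and put $z_n=\varpi(y_n)$. We must show that $h_ny_n\to a$. If $z_n=\infty$ then $h_ny_n\in\Delta_{a_n}$, so assume that $z_n\in\C$. If $b_0=\infty$, then $z_n$ is bounded or tends to $\infty$ in a different direction from $b_n$. So $|z_n-b_n|\to\infty$ and $h_nz_n-a_n\to0$. If $b_0\ne\infty$ then $\varpi(y)\ne b_0$, so $h_nz_n\to a_0$ and $h_nz_n-a_n$ is bounded. In both cases $h_ny_n\to a$.

{\em There is no cover.} Suppose that $\iota$ is an isomorphism from $H$ to a Kleinian group, and that $\eta\co\widehat\C\to\widehat S$ is an equivariant monotone surjection. Then $\eta$ has degree $\pm1$ \cite{You}, so $\iota(H)$ preserves orientation.

Let $r_1,r_2,r_3$ be the reflections in the three packing circles around $v$. The group $F_v=\langle r_1r_2,r_2r_3\rangle<H$ is a thrice-punctured sphere group with limit set $C_v$. Each of $r_1r_2$, $r_2r_3$ and $r_3r_1$ lies in a subgroup $\Z^2<H$, because it commutes with the product of the reflections in $C_v$ and in an adjacent $C_u$. So their images under $\iota$ are parabolic. Hence $\iota(F_v)$ is again a Fuchsian thrice-punctured sphere group, and its limit set is a round circle $C_v'$. Fixed points of non-trivial elements are dense in $C_v'$, so $\varpi\eta(C'_v)\subset C_v$.

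It follows that $C_v'$ and $C_u'$ are disjoint when $v\neq u$ are not adjacent. They meet when $v$ and $u$ are adjacent, since $F_v\cap F_u$ is then infinite. Deleting $v$ and its neighbors does not disconnect the honeycomb graph. So $C'_v$ bounds a closed disc $D_v'$ which misses $C_u'$ for every $u\ne v$ not adjacent to $v$. The discs of non-adjacent interstices are disjoint, so no point lies in three discs. Comparing spherical areas gives $\sum_v(\diam C_v')^2<\infty$, in the spherical metric.

The honeycomb graph contains disjoint cycles $Z_n$, of length $12n-6$, which are symmetric under $z\mapsto-z$. Put $l_n=\sum_{v\in Z_n}\diam C_v'$. By Cauchy--Schwarz $\sum_nl_n^2/n<\infty$, so $\liminf l_n=0$. The set $Y_n=\bigcup_{v\in Z_n}C_v'$ is connected and has diameter at most $l_n$. By uniform continuity, $\liminf\diam\eta(Y_n)=0$ in any metric on $\widehat S$. But $\eta(Y_n)$ meets both $\varpi^{-1}(C_v)$ and $\varpi^{-1}(-C_v)$ for each $v\in Z_n$, and as $n\to\infty$ these sets approach antipodal points of $\partial\Delta_\infty$. This is a contradiction.
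\end{proof}

\section{Proof of Relative Cannon}\label{s:proof}

To deal with parabolic subgroups which are not virtually abelian, we use the following unpinching theorem of Hruska and Walsh. It has no hypothesis on torsion.

\begin{theorem}\cite[Theorem 1.3]{HW}\label{t:unpinch}
Let $(G,\mc P)$ be relatively hyperbolic, and suppose that the action on $\partial(G,\mc P)\subset S^2$ extends to a convergence action on $S^2$. Let $\mc P'\subset\mc P$ contain every element of $\mc P$ which is not hyperbolic. Then $\partial(G,\mc P')$ embeds in $S^2$, and the action on it extends to a convergence action on $S^2$ which covers the original one.
\end{theorem}

We now restate and prove the two remaining results from the introduction.

\gfms*
\begin{proof}
Suppose first that the parabolic subgroups are virtually abelian, and let $d$ be the metric of Section \ref{s:metric}. By Propositions \ref{p:LLC} and \ref{p:local} and Theorem \ref{t:bounded}, the hypotheses of Theorem \ref{t:BK} hold. So there is a quasisymmetric homeomorphism $\psi\co(S,d)\to\widehat\C$.

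By \eqref{e:expand}, the elements of $G$ change cross-ratios in $(S,d)$ by a uniformly bounded factor. Thus $\psi G\psi^{-1}$ is uniformly quasi-M\"obius, and hence uniformly quasiconformal. By the theorem of Sullivan \cite{Sul} and Tukia \cite{Tuk}, a uniformly quasiconformal group on $\widehat\C$ is quasiconformally conjugate to a group of M\"obius transformations.\footnote{Orientation-reversing elements are allowed. The argument is written out in this generality in \cite[\S2]{OAI}.} The resulting group is discrete, since it is a convergence group. It is geometrically finite, since each limit point is conical or bounded parabolic \cite{BM}. Conversely, parabolic subgroups of Kleinian groups are virtually abelian. This proves the second assertion.

In general, $G$ is hyperbolic relative to a finite set $\mc P$ of maximal parabolic subgroups, with Bowditch boundary $\Lambda$, and each $P\in\mc P$ is finitely generated (see \cite{Yam,Hru}). Such a $P$ acts properly on a plane, so it is a discrete group of isometries of $\mathbb E^2$ or $\HH^2$. Hence it is virtually abelian or hyperbolic. Apply Theorem \ref{t:unpinch}, with $\mc P'$ the set of virtually abelian elements of $\mc P$. The covering action is faithful, non-elementary and geometrically finite, and has virtually abelian parabolic subgroups. By the first case it is conjugate to a geometrically finite Kleinian action.
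\end{proof}

\relcannon*
\begin{proof}
The action of $G$ on $\partial(G,\mc P)\cong S^2$ is a geometrically finite convergence action with finite kernel $N$, and its limit set is the whole sphere \cite{Bow}. By Theorem \ref{t:GF}, the group $G/N$ is isomorphic to a geometrically finite Kleinian group. This gives the required action of $G$ on $\HH^3$.

If the elements of $\mc P$ are virtually abelian, then Theorem \ref{t:GF} conjugates the action on $\partial(G,\mc P)$ to a Kleinian action on $\partial\HH^3$. This Kleinian group is geometrically finite and its limit set is $\partial\HH^3$, so it is a lattice.
\end{proof}

\end{document}
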